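\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newtheorem*{notation}{Notation}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\DD}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fS}{\mathfrak S}
\newcommand{\tZ}{\widetilde Z}
\newcommand{\tY}{\widetilde Y}
\newcommand{\ra}{\rightarrow}
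\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\Rea}{Re}

\begin{document}

\title[Arithmetic Monodromy of Families of Abelian Varieties]
{Arithmetic Monodromy of Families of Abelian Varieties with Many Moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{primary: 22E40. Secondary: 14D05, 14K10}


\begin{abstract}
We prove that a family of $g$-dimensional complex abelian varieties with at least $g$ moduli, whose geometric generic fibre has endomorphism ring $\Z$, has arithmetic monodromy. In particular, a Hodge generic subvariety of $\cA_g$ with thin monodromy has dimension at most $g-1$. Nothing is assumed about the degenerations of the family.
\end{abstract}

\maketitle

\section{Introduction}

Let $X\ra S$ be a principally polarised abelian scheme of relative dimension $g$ over a smooth connected complex quasi-projective variety $S$. The fundamental group of $S$ acts on the first homology of a fibre and preserves the polarisation. The image $\Gamma\subset Sp_{2g}(\Z)$ is the monodromy group of the family. The family also defines a map from $S$ to the moduli space $\cA_g$, and we call the dimension of its image the \emph{number of moduli} of the family. \\

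The Zariski closure of $\Gamma$ is well understood. By a theorem of Deligne and Andr\'e \cite{An}, a family with at least one modulus has Zariski dense monodromy in $Sp_{2g}$ exactly when it is \emph{Hodge generic}, that is, when its image lies in no proper special subvariety of $\cA_g$. Andr\'e, Corvaja and Zannier \cite[Theorem 8.1.1]{ACZ} have proved that the monodromy is Zariski dense whenever there are at least $g$ moduli and the family acquires no endomorphisms other than $\Z$ on any finite covering of $S$. \\

Much less is known about $\Gamma$ itself. Griffiths and Schmid \cite{GS} asked whether monodromy groups are \emph{arithmetic}, i.e.\ of finite index in the integral points of their Zariski closures. The examples of Deligne and Mostow \cite{DM}, Nori \cite{No} and Brav and Thomas \cite{BT} show that they may instead be \emph{thin}. On the other hand, Sarnak \cite[\S 3.5]{Sar} observes that the monodromy of a large family has almost always turned out to be arithmetic when it could be computed. This is so for hyperelliptic curves \cite{AC}, for hypersurfaces \cite{Be}, and for cyclic covers of the line with many branch points \cite{Ve2}. These proofs, like those for hypergeometric groups in \cite{SV} and \cite{Ve3}, depend on knowing generators of the group. Without such knowledge one has the Lefschetz theorems, which require a generic linear section \cite{GM} or an ample normal bundle \cite{NR}. For an arbitrary divisor in $\cA_g$ or in the moduli space of curves, with $g\geq 3$, Hain \cite{Ha} has shown that the \emph{closure} of the monodromy group in $Sp_{2g}(\widehat{\Z})$ is open. This property does not separate arithmetic groups from thin ones. \\

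We show here that the question of Griffiths and Schmid has a positive answer for every Hodge generic family with at least $g$ moduli.

\begin{theorem}\label{main}
Let $X\ra S$ be a principally polarised abelian scheme of relative dimension $g\geq 1$ with at least $g$ moduli. If its monodromy group $\Gamma$ is Zariski dense in $Sp_{2g}$, then $\Gamma$ has finite index in $Sp_{2g}(\Z)$.
\end{theorem}

After a finite \'etale base change, any polarised abelian scheme is isogenous to a principally polarised one. Hence Theorem \ref{main} and the result of \cite{ACZ} quoted above give the following.

\begin{corollary}\label{endo}
Let $X\ra S$ be a polarised abelian scheme of relative dimension $g$ with at least $g$ moduli, whose geometric generic fibre has endomorphism ring $\Z$. Then its monodromy group is an arithmetic subgroup of $Sp_{2g}(\Q)$.
\end{corollary}

For instance, every subvariety of dimension at least $g$ through a very general point of $\cA_g$ has arithmetic monodromy. Further examples are given in section \ref{examples}.

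\begin{remark}
The dimension of $\cA_g$ is $g(g+1)/2$, so Theorem \ref{main} allows codimension as large as $g(g-1)/2$. We know of no earlier criterion for arithmeticity, for Hodge generic families, in terms of the number of moduli alone.
\end{remark}

\begin{remark}
By a theorem of Grushevsky, Mondello, Salvati Manni and Tsimerman \cite{GMST}, the largest dimension of a compact Hodge generic subvariety of $\cA_g$ is $g-1$. Thus $g$ is the least number of moduli which forces a degeneration, and is the limit of any method based on local monodromy. We do not claim that thin examples with $g-1$ moduli exist. Nor do we treat families whose monodromy has a smaller Zariski closure.
\end{remark}

\subsection{Description of the Proof}
One reduces to a subvariety $Z$ of $\cA_g$ of dimension exactly $g$. As in \cite{GMST}, we intersect $Z$ with the loci where an elliptic curve splits off up to isogeny. The use of the Ax--Schanuel theorem to control such intersections comes from \cite{ACZ}, \cite{KU} and \cite{GMST}. The intersections are curves which map onto modular curves, and we extract two pieces of information from them.

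First, many of these maps are branched. We deduce that for every rational vector $v$ in a certain open cone, the stabiliser of $v$ in $\Gamma$ is Zariski dense in its stabiliser in $Sp_{2g}$ (Proposition \ref{stabilisers}).

Secondly, we let the elliptic curve degenerate, and count the points of intersection as they move to the boundary of $Z$. The count shows that almost every $v$ lies in an isotropic subspace $W$ for which $\Gamma$ contains at least $\dim W$ independent unipotent elements with logarithms in $S^2W$ (Proposition \ref{count}).

These two properties imply arithmeticity, by an induction in which the symplectic space is replaced by $v^{\perp}/\Q v$ (Proposition \ref{induction}). The induction ends with the theorem of Tits, Raghunathan and Venkataramana on unipotent generators. We apply that theorem in the manner of \cite{SV} and \cite{Ve3}: a single element of a unipotent radical is spread out to a lattice by an irreducible action of the Levi part.

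\section{Preliminary Results}

\subsection{The Siegel Space}

\begin{notation}
Put $V_{\Z}=\Z^g\times \Z^g$, with the form
\[\langle (a,b),(a',b')\rangle=a\cdot b'-b\cdot a'.\]
Let $V=V_{\Z}\otimes \Q$ and $G=Sp(V)$. A point $z$ of the Siegel space $\HH_g$ is a Lagrangian subspace $F_z\subset V_{\C}$ on which $-i\langle \xi,\bar\xi\rangle$ is positive definite. In the coordinates given by any symplectic basis of $V_{\Z}$, we have $F_z=\{(\Omega y,y):y\in \C^g\}$, where $\Omega$ is symmetric and $\Ima \Omega$ is positive definite. Moreover,
\begin{equation}\label{norm1}
-i\langle \xi,\bar\xi\rangle=2\,{}^ty\,(\Ima \Omega)\,\bar y \quad {\rm for} \quad \xi=(\Omega y,y).
\end{equation}
We write $\HH$ for $\HH_1$. Let $\Gamma(3)$ be the principal congruence subgroup of level three. It is torsion-free, and its quasi-unipotent elements are unipotent. Put $\cA=\Gamma(3)\backslash \HH_g$ and let $\varpi:\HH_g\ra \cA$ be the quotient map. \\

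By a \emph{pair} we mean $p=(v,w)\in V_{\R}^2$ with $\langle v,w\rangle>0$. Let $\Pi=\Pi_p$ be the plane it spans, and let $D_p$ be the set of $z\in \HH_g$ with $F_z\cap \Pi_{\C}\neq 0$. For $z\in D_p$, this intersection is spanned by $\xi=w+\tau v$ for a unique $\tau=\tau_p(z)\in \HH$, and
\begin{equation}\label{norm2}
-i\langle \xi,\bar\xi\rangle=2\,(\Ima \tau)\,\langle v,w\rangle .
\end{equation}
Since $F_z\subset \xi^{\perp}$, we have $F_z=\C\xi\oplus (F_z\cap \Pi^{\perp}_{\C})$. Thus $D_p=\HH\times \HH_{g-1}$ is a totally geodesic submanifold of codimension $g-1$, and $\tau_p$ is the first projection. We view $Sp(\Pi^{\perp})$ as the subgroup of $G$ which fixes $\Pi$ pointwise, and similarly $Sp(\Pi)$.
\end{notation}

\subsection{Hodge Generic Points}\label{reduction}

A dominant morphism of smooth connected varieties maps the fundamental group onto a subgroup of finite index. This proves Theorem \ref{main} for $g=1$, and we assume from now on that $g\geq 2$. It also allows us, after adding a level structure, to replace $S$ by a smooth Zariski open subset of the closure of its image in $\cA$. As long as the dimension exceeds $g$, passing to a general hyperplane section does not change the monodromy group \cite[Part II, \S 1.2]{GM}. We are therefore reduced to the following situation.

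\begin{notation}
$Z\subset \cA$ is a smooth, connected, locally closed algebraic subvariety of dimension $g$, and $\tZ$ is a connected component of $\varpi^{-1}(Z)$. The stabiliser $\Gamma$ of $\tZ$ in $\Gamma(3)$ is Zariski dense in $G$. We have $Z=\Gamma\backslash \tZ$.
\end{notation}

A point is called Hodge generic if its Mumford--Tate group is $GSp(V)$. As $\Gamma$ is Zariski dense, the Hodge generic points of $\tZ$ form the complement of a countable union of proper analytic subsets. Since $G$ is almost simple, the only weakly special subvarieties of $\cA$ through a Hodge generic point are that point and $\cA$ itself \cite{Mo}. We use the Ax--Schanuel theorem of Mok, Pila and Tsimerman \cite[Theorem 1.1]{MPT} in the following form.

\begin{theorem}\label{AS}
Let $M$ be a closed algebraic subvariety of the Lagrangian Grassmannian of $V_{\C}$, and $Z'$ a closed algebraic subvariety of $\cA$. If an irreducible component $U$ of $M\cap \varpi^{-1}(Z')$ satisfies
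\[\dim U>\dim M+\dim Z'-\dim \cA,\]
then $\varpi(U)$ lies in a proper weakly special subvariety.
\end{theorem}

Taking for $Z'$ the closure of $Z$, we obtain

\begin{lemma}\label{isolated}
Let $M$ be a closed algebraic subvariety of codimension at least $g$ in the Lagrangian Grassmannian. Then every Hodge generic point of $M\cap \tZ$ is an isolated point of $M\cap \tZ$.
\end{lemma}

The lemma applies in particular to the variety of Lagrangians containing a given non-zero vector, which has codimension $g$.

\subsection{Coordinates at the Boundary}

The next lemma is a form of the nilpotent orbit theorem \cite{Sch}. We give the proof, which is elementary in weight one. We call a \emph{rational cone} the set of non-negative real combinations of finitely many matrices $\ell\,{}^t\ell$, where the $\ell$ are integral column vectors. By completing squares, any finite set of rational positive semi-definite matrices lies in a rational cone. Hence so does some neighbourhood of any real positive definite matrix.

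\begin{lemma}\label{charts}
There are finitely many subsets $\fS\subset \tZ$ whose $\Gamma$-translates cover $\tZ$, with the following properties. For each $\fS$ there are a symplectic basis of $V_{\Z}$ and integral symmetric positive semi-definite matrices $N_1,\ldots,N_r$, with $r\geq 0$, such that in this basis:
\begin{enumerate}
\item the maps $(a,b)\mapsto (a+N_ib,b)$ belong to $\Gamma$;
\item for $\Omega\in \fS$, we have $\Rea \Omega=O(1)$ and $\Ima \Omega=\sum y_iN_i+O(1)$ for some $y_i\geq 0$;
\item for $\Omega\in \fS$, the matrix $\Ima \Omega$ lies in a fixed rational cone, and its eigenvalues are at least a fixed $\kappa>0$;
\item for $\xi\in V_{\C}$, the number of isolated points of $\{z\in \fS:\xi\in F_z\}$ is bounded independently of $\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a smooth compactification of $Z$ whose boundary is a divisor with simple normal crossings. Each of its points is the centre of a polydisc, with coordinates $s=(s_1,\ldots,s_g)$, in which $Z$ is given by $s_1\cdots s_r\neq 0$. Put $s_j=\exp(2\pi i z_j)$ for $j\leq r$, and lift the punctured polydisc to $\tZ$.

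The local monodromies commute and are unipotent. By the monodromy theorem in weight one \cite{Sch}, every non-negative integral combination of their logarithms $n_1,\ldots,n_r$ has square zero. Hence $n_in_j=0$ for all $i,j$, and the images of the $n_i$ span an isotropic subspace. Choose a symplectic basis in which this subspace lies in $\Q^g\times 0$. Then $n_i(a,b)=(N_ib,0)$ with $N_i$ integral and symmetric. This gives (1), and shows that
\[\Omega=\sum z_jN_j+\Psi(s)\]
with $\Psi$ holomorphic on the punctured polydisc.

For $y\in \Z^g$, the function $\exp(2\pi i\,{}^ty\Omega y)$ is single valued, bounded and nowhere zero on the punctured polydisc. It is therefore the product of a monomial in $s_1,\ldots,s_r$ with a unit on the whole polydisc. The exponent of $s_j$ must be ${}^tyN_jy$. Hence the $N_j$ are positive semi-definite, and $\Psi$ extends holomorphically to the polydisc.

If $y\neq 0$ is a real vector killed by all the $N_j$, then the pluriharmonic function $\Ima\, {}^ty\Psi y$ is positive off the boundary divisor. By the minimum principle it is positive at the origin. Consequently $y_0\sum N_j+\Ima \Psi(0)$ is positive definite for some $y_0>0$.

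Let $\fS$ be the image in $\tZ$ of the region $|s_j|\leq \epsilon$ (all $j$), $0\leq \Rea z_j\leq 1$ ($j\leq r$), where $\epsilon$ is small. Then (2) is clear, and (3) follows from
\[\Ima \Omega=\sum (\Ima z_j-y_0)N_j+\Big(y_0\sum N_j+\Ima \Psi(s)\Big).\]
The set $\fS$ is definable in the o-minimal structure $\R_{an,exp}$ \cite{DrM}. The fibres of a definable family have a bounded number of connected components, which gives (4). Finitely many of the shrunken polydiscs cover the compactification.
\end{proof}

\subsection{Two Lemmas on Lattice Points}

In the first lemma, the bound for $b$ is akin to a known bound for weighted least squares \cite{St}.

\begin{lemma}\label{box}
Let $\ell_1,\ldots,\ell_J\in \Z^k$ be non-zero. There is a constant $C$ with the following property. Suppose that $N=\sum c_j\,\ell_j{}^t\ell_j$ is positive definite, where $c_j\geq 0$. Suppose that $\alpha,b\in \Z^k$ are non-zero and $\alpha=Nb$, and put $m=\alpha\cdot b$. Then one can select from the $\ell_j$ a basis $e_1,\ldots,e_k$ of $\Q^k$ such that, writing $\alpha=\sum \alpha_ie_i$ and $b_i=e_i\cdot b$, we have
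\[|\alpha_i|\leq Cm,\quad |b_i|\leq Cm,\quad |\alpha_ib_i|\leq Cm \quad (1\leq i\leq k).\]
In particular, $\alpha$ and $b$ are $O(m)$.
\end{lemma}

\begin{proof}
All implied constants depend only on the $\ell_j$. Having chosen $e_1,\ldots,e_{i-1}$, let $J_i$ be the set of $j$ such that $\ell_j$ is not in their span. Let $d_i$ be the largest $c_j$ with $j\in J_i$, and let $e_i$ be a corresponding $\ell_j$. Then $d_1\geq \cdots \geq d_k>0$. We have
\[m=\sum c_j(\ell_j\cdot b)^2,\qquad \alpha=\sum c_j(\ell_j\cdot b)\,\ell_j .\]
The first formula gives $d_ib_i^2\leq m$. In the second, only the indices $j\in J_i$ contribute to $\alpha_i$, so that
\[|\alpha_i|\ll \sum_{j\in J_i}c_j\,|\ell_j\cdot b| .\]
The right side is at most $m$, because the $\ell_j\cdot b$ are integers. By the Cauchy--Schwarz inequality it is also $O(\sqrt{d_im})$. This proves the bounds for $\alpha_i$ and $\alpha_ib_i$.

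Let $h$ be the largest index with $\alpha_h\neq 0$. The $\alpha_i$ have bounded denominators, so $d_hm\gg 1$. For $i\leq h$ we get $b_i^2\leq m/d_h\ll m^2$.

Now let $i>h$. Define $b'\in \R^k$ by $e_l\cdot b'=b_l$ for $l<i$ and $e_l\cdot b'=0$ for $l\geq i$. Then $(b'-b)\cdot Nb=(b'-b)\cdot \alpha=0$, whence ${}^tb'Nb'\geq {}^tbNb$. Since $\ell_j\cdot b=\ell_j\cdot b'$ for $j\notin J_i$, it follows that
\[d_ib_i^2\leq \sum_{j\in J_i}c_j(\ell_j\cdot b)^2\leq \sum_{j\in J_i}c_j(\ell_j\cdot b')^2\ll d_i\max_{l<i}b_l^2 .\]
By induction on $i$, all the $b_i$ are $O(m)$.
\end{proof}

\begin{lemma}\label{few}
Let $N_1,\ldots,N_r$ be rational symmetric positive semi-definite $k\times k$ matrices whose sum is positive definite. Suppose that they span a space of dimension less than $k$. For $T\geq 2$, consider the $(\alpha,b)\in \Z^k\times \Z^k$ such that $1\leq \alpha\cdot b\leq T$ and $\alpha=\sum c_iN_ib$ for some real $c_i>0$. Their number is $O(T^{k-1/2}(\log T)^k)$.
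\end{lemma}

\begin{proof}
The $N_i$ lie in a rational cone, so Lemma \ref{box} applies. There are finitely many possibilities for the basis $e_1,\ldots,e_k$, and we fix one. For each $i$ there is then a power of two $L_i$, with $1\leq L_i\ll \sqrt T$, such that one of $\alpha_i,b_i$ is at most $L_i$ in absolute value and the other is $O(T/L_i)$. Call the first the small coordinate and the other the large coordinate.

Fix the $L_i$, and fix which coordinates are small. There are $O((\log T)^k)$ ways to do so. Fix also the values of the small coordinates, in one of $O(\prod L_i)$ ways.

Let $P$ be the set of $i$ for which $\alpha_i$ is the small coordinate, and $Q$ its complement. In the coordinates $\alpha_i,b_i$, the equation reads $\alpha=Mb$, where $M$ is positive definite and lies in a fixed linear space of dimension less than $k$. The large coordinates are given by
\[b_P=M_{PP}^{-1}(\alpha_P-M_{PQ}b_Q),\qquad \alpha_Q=M_{QP}b_P+M_{QQ}b_Q .\]
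These are $k$ rational functions, of bounded degree, in fewer than $k$ variables. Hence they satisfy a non-zero polynomial equation whose degree is bounded in terms of $k$.

A non-zero polynomial of degree $D$ has at most $D\prod |A_i|/\min |A_i|$ zeros in a product of finite sets $A_1\times \cdots \times A_k$. Here we may take $|A_i|\asymp T/L_i\gg \sqrt T$. So there are $O(T^{k-1/2}/\prod L_i)$ possibilities for the large coordinates, and the Lemma follows.
\end{proof}

\section{An Inductive Step for Integral Symplectic Groups}

In this section only, $V$ is any symplectic space over $\Q$ of dimension $2g\geq 4$, and $\Gamma$ is any Zariski dense subgroup of $G=Sp(V)$ which stabilises a lattice.

\begin{notation}
For a non-zero $v\in V$, let $G_v$ and $\Gamma_v$ be its stabilisers in $G$ and $\Gamma$, and put $V_v=v^{\perp}/\Q v$. Then $G_v$ is the semi-direct product of $Sp(V_v)$ with a Heisenberg group $U_v$. The quotient of $U_v$ by its centre is the standard representation $V_v$ of $Sp(V_v)$. We write $\fg_v$ and $\fu_v$ for the Lie algebras. The group $U_v$ is the unipotent radical of the parabolic subgroup which stabilises the line $\Q v$. \\

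Let $W\subset V$ be an isotropic subspace. We identify $S^2W$ with the space of elements of $\mathfrak{sp}(V)$ whose image lies in $W$, the product $xy$ acting by $u\mapsto \langle x,u\rangle y+\langle y,u\rangle x$. The composite of any two such elements is zero. Hence
\[\fn(W)=\{N\in S^2W:\ 1+mN\in \Gamma \ \text{ for some integer } m\geq 1\}\]
is a $\Q$-vector space. We say that $W$ is \emph{rich} if $W\neq 0$ and $\dim \fn(W)\geq \dim W$. The $\Gamma$-translates of a rich subspace are rich.
\end{notation}

\begin{proposition}\label{induction}
Let $W$ be a rich isotropic subspace of dimension at least two. Suppose that the non-zero $v\in W$ for which $\Gamma_v$ is Zariski dense in $G_v$ form a Zariski dense subset of $W$. Then $\Gamma$ is arithmetic.
\end{proposition}

\subsection{Two Theorems on Arithmetic Groups}

The first theorem is the symplectic case of results of Tits \cite{Ti}, Raghunathan \cite{Ra} and Venkataramana \cite{Ve1}. For the second, see \cite[\S 16]{BMS} or \cite[Chapter IX]{Ma}.

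\begin{theorem}\label{generators}
Let $g\geq 2$, and let $U,U^-$ be the unipotent radicals of two opposite proper parabolic $\Q$-subgroups of $Sp_{2g}$. A subgroup of $Sp_{2g}(\Z)$ containing subgroups of finite index in $U(\Z)$ and in $U^-(\Z)$ has finite index in $Sp_{2g}(\Z)$.
\end{theorem}

\begin{theorem}\label{vanishing}
If $h\geq 2$ and $\Lambda$ is an arithmetic subgroup of $Sp_{2h}(\Q)$, then $H^1(\Lambda,\Q^{2h})=0$.
\end{theorem}

\subsection{Stabilisers of Vectors}

\begin{lemma}\label{lift}
Suppose that $\Gamma_v$ is Zariski dense in $G_v$. Then $\Gamma$ is arithmetic in each of the following cases:
\begin{enumerate}
\item $\Gamma$ contains a non-central element of $U_v$;
\item $g\geq 3$ and the image of $\Gamma_v$ in $Sp(V_v)$ is arithmetic.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (1), the image of $\Gamma\cap U_v$ in $V_v$ spans a non-zero subspace stable under $\Gamma_v$, and hence spans $V_v$. Taking commutators, we see that $\Gamma\cap U_v$ is Zariski dense in $U_v$. It therefore has finite index in the integral points of $U_v$. Choose $\gamma\in \Gamma$ with $\langle v,\gamma v\rangle\neq 0$. The stabilisers of the lines $\Q v$ and $\Q\gamma v$ are opposite, and Theorem \ref{generators} applies.

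Suppose that (2) holds and (1) does not. Then the image of $\Gamma_v$ in $V_v\rtimes Sp(V_v)$ is the graph of a cocycle on an arithmetic subgroup of $Sp(V_v)$. By Theorem \ref{vanishing}, this image is conjugate into $Sp(V_v)$. That contradicts the Zariski density of $\Gamma_v$.
\end{proof}

\begin{lemma}\label{excess}
Suppose that $\dim \fn(W)>\dim W$ for some isotropic subspace $W$. Then $\Gamma_x$ is Zariski dense in $G_x$ for every non-zero $x\in V$.
\end{lemma}

\begin{proof}
We extend scalars to $\C$. For $h\in G$, the linear map
\[\fn(W)\ra W,\qquad N\mapsto Nh^{-1}x\]
has a non-zero kernel $K(h)$. Let $G^{\circ}$ be the non-empty Zariski open set of $h$ for which $\dim K(h)$ is minimal and $h^{-1}x\notin W$. It is stable under left multiplication by $G_x$. Put $L(h)=hK(h)h^{-1}\subset \fg_x$. Then $L$ is a morphism from $G^{\circ}$ to a Grassmannian, and $L(sh)=sL(h)s^{-1}$ for $s\in G_x$. Hence the $L(h)$ span an ideal $I$ of $\fg_x$.

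Let $\fs$ be the Lie algebra of the Zariski closure of $\Gamma_x$. For $\gamma\in \Gamma\cap G^{\circ}$, the space $K(\gamma)$ is rational, so $L(\gamma)$ is spanned by logarithms of elements of $\Gamma_x$. Thus $L(\gamma)\subset \fs$. As $\Gamma$ is Zariski dense, $L(h)\subset \fs$ for all $h\in G^{\circ}$, and so $I\subset \fs$.

Let $N\in L(h)$ act trivially on $V_x$. Then $N(x^{\perp})\subset hW\cap \C x=0$. The image of $N$ is the orthogonal complement of its kernel, so it also lies in $hW\cap \C x$, and $N=0$. Therefore $I$ has non-zero image in the simple Lie algebra $\mathfrak{sp}(V_x)$, and maps onto it. It follows that $[I,\fu_x]$ maps onto $V_x$. Hence $I$ contains $\fu_x$, and $I=\fg_x$. Since $G_x$ is connected, the Lemma follows.
\end{proof}

\subsection{Proof of the Proposition}

We use induction on $k=\dim W$. Call a non-zero $v\in W$ good if $\Gamma_v$ is Zariski dense in $G_v$.

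Suppose first that $\fn(W)$ contains an element $vw$, with $v$ good and $w\in W\setminus \Q v$. Then $\Gamma$ contains $1+m\,vw$ for some $m\geq 1$. This is a non-central element of $U_v$, and Lemma \ref{lift}(1) applies.

Suppose that there is no such element. Then $\fn(W)\neq S^2W$, since $k\geq 2$. The squares of the good vectors span $S^2W$, so there is a good $v$ with $v^2\notin \fn(W)$. For this $v$ we have $\fn(W)\cap vW=0$. Put $W'=W/\Q v\subset V_v$. The natural map $S^2W\ra S^2W'$ has kernel $vW$, so it is injective on $\fn(W)$. This forces $k(k-1)/2\geq k$, so that $g\geq k\geq 3$. In particular, the case $k=2$ is proved.

The image $\Gamma'$ of $\Gamma_v$ in $Sp(V_v)$ is Zariski dense and stabilises a lattice. For the group $\Gamma'$, we have
\[\dim \fn(W')\geq k>\dim W'\geq 2 .\]
By Lemma \ref{excess}, all non-zero vectors of $W'$ are good for $\Gamma'$. By induction $\Gamma'$ is arithmetic, and by Lemma \ref{lift}(2) so is $\Gamma$. \qed

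\section{Curves along which an Elliptic Factor Splits Off}

We return to the notation of subsection \ref{reduction}.

\subsection{The Curves $\cY_p$}\label{curves}

\begin{notation}
Let $p$ be a rational pair. We denote by $\cY_p$ the union of the one-dimensional irreducible components of $\tZ\cap D_p$ on which $\tau_p$ is not constant. For $\gamma\in \Gamma$ we have $\gamma\cY_p=\cY_{\gamma p}$ and $\tau_{\gamma p}(\gamma z)=\tau_p(z)$.

Put $\Lambda_1=\Gamma(3)\cap Sp(\Pi)$ and $\Lambda_2=\Gamma(3)\cap Sp(\Pi^{\perp})$. The quotient of $D_p$ by $\Lambda_1\times \Lambda_2$ is the product $C\times \cA'$ of a modular curve and a Siegel modular variety. The map $C\times \cA'\ra \cA$ is algebraic \cite{Bo}. We write $Z_p$ for the inverse image of $Z$ in $C\times \cA'$.

An irreducible component $\tY$ of $\cY_p$ covers an irreducible component of $Z_p$, which is an algebraic curve dominating $C$. Let $Y$ be the normalisation of this curve. The image $\Gamma_Y$ of $\pi_1(Y)$ in $\Lambda_1\times \Lambda_2$ is the stabiliser of $\tY$. An element which stabilises $\tY$ must preserve the connected component $\tZ$ of $\varpi^{-1}(Z)$. Thus $\Gamma_Y\subset \Gamma$.
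\end{notation}

\begin{lemma}\label{covering}
There is a closed discrete set $\Sigma_p\subset \HH$ such that $\tau_p:\cY_p\ra \HH$ is a covering map over $\HH\setminus \Sigma_p$. Moreover, if $\tau\notin \Sigma_p$, then each point of $\cY_p$ above $\tau$ is isolated in $\{z\in \tZ:w+\tau v\in F_z\}$.
\end{lemma}

\begin{proof}
Consider the union of the one-dimensional components of $Z_p$ which dominate $C$. Over the complement of a finite subset of $C$, this union is finite and \'etale over $C$, and is disjoint from the other components of $Z_p$. Let $\Sigma_p$ be the inverse image in $\HH$ of this finite set. The inverse image of the union in $D_p$ is then a covering of $\HH\setminus \Sigma_p$, and $\cY_p$ is open and closed in that inverse image.
\end{proof}

\subsection{A Branch Point}

\begin{notation}
Let $\cP$ be the projective bundle of all $(z,[\xi])$ with $z\in \tZ$ and $0\neq \xi\in F_z$. It has dimension $2g-1$. Define
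\[\delta:\cP\ra \PP(V_{\C}),\qquad \delta(z,[\xi])=[\xi].\]
This is a $\Gamma$-equivariant map between manifolds of the same dimension. Let $\cR$ be its critical locus.
\end{notation}

\begin{lemma}\label{branch}
There is a point $(z_1,[\xi_1])\in \cP$ with the following properties.
\begin{enumerate}
\item $z_1$ is Hodge generic.
\item In suitable local coordinates centred at $(z_1,[\xi_1])$ and at $[\xi_1]$, we have $\delta(u,u')=(u^d,u')$, where $u\in \C$, $u'\in \C^{2g-2}$ and $d\geq 2$.
\item The line joining $[\xi_1]$ and $[\bar\xi_1]$ is transverse at $[\xi_1]$ to the hypersurface $E=\delta(\{u=0\})$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{isolated}, a point of $\cP$ above a Hodge generic point is isolated in its $\delta$-fibre. So $\delta$ is a finite map near such a point, and $\cR\neq \cP$. In terms of local coordinates on $\tZ$, and with $\xi=(\Omega y,y)$, the equation of $\cR$ is
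\[J_z(y)=\det\big((\partial_1\Omega)y,\ldots,(\partial_g\Omega)y\big)=0 .\]
Choose a Hodge generic $z_0$ at which the form $J_{z_0}$ is not identically zero. It has degree $g$ in $g\geq 2$ variables, so $\cR$ has a point above $z_0$. Near this point $\delta$ is finite. Also the projection $\cR\ra \tZ$ is open there, since its fibres have dimension $g-2$.

At a general point of its critical hypersurface, a finite map has the form (2). We fix such a coordinate polydisc. The points of $\{u=0\}$ which satisfy (1) are dense, by openness. The points at which (3) fails form a closed real analytic subset of the connected manifold $E$. It therefore suffices to show that (3) cannot fail everywhere on $E$.

Suppose that it does. Parametrise $E$ holomorphically by $s\mapsto [\xi(s)]$. Let $\theta(s)$ be a non-zero linear form on $V_{\C}$, holomorphic in $s$, which defines the tangent hyperplane of $E$ at $[\xi(s)]$. The function $\theta(s)\big(\overline{\xi(s')}\big)$ is holomorphic in $s$, antiholomorphic in $s'$, and zero for $s=s'$. Hence it vanishes identically. Consequently $E$ lies in a hyperplane $\PP(a^{\perp})$, where $0\neq a\in V_{\C}$.

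The set $\{z\in \tZ:a\in F_z\}$ is a proper analytic subset of $\tZ$, because $\Gamma a$ spans $V_{\C}$. Over its complement, the points $(z,[\xi])$ of $\cP$ with $\langle \xi,a\rangle=0$ form a $\PP^{g-2}$-bundle $\cP_a$. This is a connected manifold of dimension $2g-2$, and $\{u=0\}$ contains a non-empty open subset of it. Therefore $\cP_a\subset \cR$. By equivariance, $\cP_{\gamma a}\subset \cR$ for all $\gamma\in \Gamma$.

Thus for every $\gamma$, either $\gamma a\in F_{z_0}$, or $J_{z_0}$ vanishes on the hyperplane $F_{z_0}\cap (\gamma a)^{\perp}$ of $F_{z_0}$. There are only finitely many such hyperplanes, and each determines the line spanned by $\gamma a$ in $V_{\C}/F_{z_0}$. So $\Gamma a$ lies in a finite union of subspaces of dimension $g+1<2g$. This is impossible, since $\Gamma a$ is Zariski dense in $V_{\C}$.
\end{proof}

\begin{notation}
Write $\xi_1=w_1+iv_1$ with $v_1,w_1$ real. By (\ref{norm2}), $p_1=(v_1,w_1)$ is a pair. For a pair $p=(v,w)$ near $p_1$, consider the curve $\tau\mapsto [w+\tau v]$ near $\tau=i$. By Lemma \ref{branch}(3), it is a graph over the first coordinate $t$ of the target of $\delta$. Say it is given by $u'=f_p(t)$ and $\tau=h_p(t)$, where $h_p$ is injective. Let $c_p(u)$ be the image in $\tZ$ of the point $(u,f_p(u^d))$ of $\cP$.

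We obtain a disc $\DD$ about $0$, a neighbourhood $\cB=\cB_1\times \cB_2$ of $p_1$ which is a product of open balls in $V_{\R}$, and holomorphic maps
\[c_p:\DD\ra \tZ\cap D_p,\qquad \tau_p(c_p(u))=h_p(u^d) \qquad (p\in \cB).\]
They depend continuously on $p$, and $c_{p_1}(0)=z_1$. Each $c_p$ is injective, because a point $z\in D_p$ determines the line $F_z\cap \Pi_{\C}$. Taking $\DD$, and then $\cB$, small enough, we may assume the following.
\begin{itemize}
\item[(a)] All the $c_p(\DD)$ lie in one open set $\mathcal O\subset \HH_g$ which is disjoint from its translates by non-trivial elements of $\Gamma(3)$.
\item[(b)] All the sets $\tau_p(c_p(\DD))$ contain a fixed neighbourhood of $i$.
\end{itemize}
Since $\delta$ is finite-to-one on the coordinate polydisc, each point $c_p(u)$ is isolated in its fibre of $\tau_p:\tZ\cap D_p\ra \HH$. Hence for rational $p\in \cB$, the disc $c_p(\DD)$ lies in an irreducible component $\tY$ of $\cY_p$. From now on, $Y$ and $\Gamma_Y$ refer to this component.
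\end{notation}

\subsection{Zariski Density of Stabilisers}

\begin{lemma}\label{projection}
If $\cB$ is small enough, then for every rational $p\in \cB$ the projection of $\Gamma_Y$ to $Sp(\Pi^{\perp})$ is Zariski dense.
\end{lemma}

\begin{proof}
Otherwise the assertion fails for a sequence of rational pairs $p^{(j)}\ra p_1$. For each of them, the theorem of Deligne and Andr\'e \cite{An} shows that the image of $Y$ in $\cA'$ is a point or lies in a proper special subvariety. Hence $c_{p^{(j)}}(\DD)$ lies in $M_j=\HH\times D_j$, where $D_j$ is a proper totally geodesic complex submanifold of $\HH_{g-1}$. The submanifold $M_j$ is totally geodesic, of codimension at least $g$ in $\HH_g$.

Realise $\HH_g$ as a bounded domain by the Harish-Chandra embedding, with $z_1$ as origin. A totally geodesic complex submanifold through the origin is the intersection of the domain with a linear subspace \cite[Chapter II]{Sat}. Choose $g_j\in G(\R)$ tending to $1$, with $g_jc_{p^{(j)}}(0)=z_1$. Then $g_jM_j$ lies in a linear subspace $L_j$ of codimension $g$. After passing to a subsequence, $L_j$ converges to a subspace $L$ of codimension $g$, and $c_{p_1}(\DD)\subset L$. The closure of $L$ in the Lagrangian Grassmannian is algebraic, and $z_1$ is not isolated in $L\cap \tZ$. This contradicts Lemma \ref{isolated}.
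\end{proof}

We fix $\cB$ as in this lemma.

\begin{lemma}\label{levi}
For every rational $p\in \cB$, the group $\Gamma\cap Sp(\Pi^{\perp})$ is Zariski dense in $Sp(\Pi^{\perp})$.
\end{lemma}

\begin{proof}
The group $K=\Gamma_Y\cap \Lambda_2$ is torsion-free, and is normalised by the projection of $\Gamma_Y$ to $Sp(\Pi^{\perp})$. By Lemma \ref{projection}, and since $Sp(\Pi^{\perp})$ is almost simple, it is enough to show that $K\neq 1$.

Suppose that $K=1$. As $Y$ dominates $C$, the image $\Lambda_1'$ of $\Gamma_Y$ in $\Lambda_1$ has finite index. Then $\Gamma_Y$ is the graph of a homomorphism $\rho:\Lambda_1'\ra \Lambda_2$ with Zariski dense image. The map $Y\ra C$ factors through $C'=\Lambda_1'\backslash \HH$. The local system on $Y$ with fibre $\Pi^{\perp}$ is the pull-back of the local system on $C'$ defined by $\rho$.

Let $\zeta=\exp(2\pi i/d)$. The function $\tau_p$ takes the same value at $c_p(u)$ and at $c_p(\zeta u)$. So $u\mapsto (c_p(u),c_p(\zeta u))$ defines a non-constant map from $\DD$ to the algebraic curve $Y\times_{C'}Y$. Let $Y'$ be the normalisation of the irreducible component which contains its image.

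The two projections $Y'\ra Y$ give two polarised variations of Hodge structure of the same weight on a single local system, namely the one pulled back from $C'$. Since $Y'$ dominates $C'$, this local system is absolutely irreducible. By the theorem of the fixed part \cite[\S 7]{Sch}, the flat homomorphisms from one variation to the other form a Hodge structure of weight zero. It has dimension one, so the identity is of type $(0,0)$. Therefore
\[F_{c_p(u)}\cap \Pi^{\perp}_{\C}=F_{c_p(\zeta u)}\cap \Pi^{\perp}_{\C}.\]
The intersections with $\Pi_{\C}$ also agree. Hence $c_p(u)=c_p(\zeta u)$, which contradicts the injectivity of $c_p$.
\end{proof}

\begin{proposition}\label{stabilisers}
For every rational $v$ in the open cone $\R_{>0}\cB_1$, the group $\Gamma_v$ is Zariski dense in $G_v$.
\end{proposition}

\begin{proof}
After scaling by a rational number, we may assume that $v\in \cB_1$. Choose rational $w,w'\in \cB_2$ such that $(v,w)$ and $(v,w')$ span distinct planes $\Pi$ and $\Pi'$. By Lemma \ref{levi}, the Lie algebra $\fs$ of the Zariski closure of $\Gamma_v$ contains the two distinct Levi subalgebras $\mathfrak{sp}(\Pi^{\perp})$ and $\mathfrak{sp}(\Pi'^{\perp})$ of $\fg_v$. In particular,
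\[\fs=\mathfrak{sp}(\Pi^{\perp})\oplus (\fs\cap \fu_v).\]
If $\fs\cap \fu_v$ were central, then $[\fs,\fs]=\mathfrak{sp}(\Pi^{\perp})$ would contain $\mathfrak{sp}(\Pi'^{\perp})$, which is false. So $\fs\cap \fu_v$ has non-zero image in the irreducible module $V_v$, and maps onto it. Taking brackets, we get $\fu_v\subset \fs$, and $\fs=\fg_v$.
\end{proof}

\section{The Arithmeticity of $\Gamma$}

\subsection{Existence of Rich Subspaces}

\begin{proposition}\label{count}
The number of $v\in V_{\Z}\cap R\cB_1$ which lie in no rich isotropic subspace is $O(R^{2g-1}(\log R)^g)$ as $R\ra \infty$.
\end{proposition}

\begin{proof}
Let $\mathcal E$ be the set of integral pairs $p=(v,w)\in R\cB$ such that $v$ lies in no rich subspace. There are $\gg R^{2g}$ integral vectors $w$ in $R\cB_2$, so it suffices to prove that
\begin{equation}\label{goal}
|\mathcal E|\ll R^{4g-1}(\log R)^g .
\end{equation}
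For $p\in \mathcal E$ put $m=m(p)=\langle v,w\rangle$. Then $1\leq m\leq T$, where $T\asymp R^2$. The implied constants below do not depend on $R$. \\

\emph{Moving the points.} The union of the sets $\Sigma_p$ of Lemma \ref{covering}, over all rational pairs, is countable. Choose a small real number $x$ such that the half-line $\tau(t)=x+it$, $t\geq 1$, avoids this union. Scaling a pair changes neither $\cY_p$ nor $\tau_p$. So by (a) and (b), for each $p\in \mathcal E$ there is a point $z_p(1)\in \cY_p\cap \mathcal O$ above $\tau(1)$. Let $z_p(t)$ be the lift of the half-line to $\cY_p$ which starts at this point.

For each $t$, the elements $(p,z_p(t))$, $p\in \mathcal E$, lie in distinct $\Gamma$-orbits. Indeed, suppose that $\gamma p=p'$ and $\gamma z_p(t)=z_{p'}(t)$. By the uniqueness of lifts, $\gamma z_p(1)=z_{p'}(1)$. Both $z_p(1)$ and $z_{p'}(1)$ lie in $\mathcal O$, so $\gamma=1$. \\

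\emph{Reduction to the boundary.} Let $t>T/\kappa$, where $\kappa$ is as in Lemma \ref{charts}(3) for all the sets $\fS$. For each $p\in \mathcal E$, choose $\gamma\in \Gamma$ and one of these sets such that $\gamma z_p(t)\in \fS$. In the basis attached to $\fS$, let $\Omega$ be the matrix of $\gamma z_p(t)$, and write
\[\gamma v=(\alpha,\beta),\qquad \gamma w=(a,b).\]
The vector $\gamma w+\tau(t)\gamma v$ equals $(\Omega y,y)$ with $y=b+\tau(t)\beta$. Comparing (\ref{norm1}) with (\ref{norm2}), we get
\[\kappa\,t^2|\beta|^2\leq {}^ty\,(\Ima \Omega)\,\bar y=tm .\]
As $\beta$ is integral, $\beta=0$. Hence $m=\alpha\cdot b$ and $a+\tau(t)\alpha=\Omega b$. That is,
\begin{equation}\label{realimag}
\alpha=t^{-1}(\Ima \Omega)\,b,\qquad a=(\Rea \Omega)\,b-x\alpha .
\end{equation}
By Lemma \ref{charts}(3), we may apply Lemma \ref{box} to $t^{-1}\Ima \Omega$. It shows that $\alpha$ and $b$ are $O(T)$. By Lemma \ref{charts}(2), so is $a$. These bounds do not depend on $t$.

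Since $\mathcal E$ is finite, there is a sequence $t_j\ra \infty$ along which, for every $p\in \mathcal E$, the datum $(\fS,\alpha,a,b)$ is constant. Look at any one of the times $t_j$. The points $\gamma z_p(t_j)$ attached to different pairs $p$ with the same datum are distinct, by the first step. By Lemma \ref{covering}, they are isolated points of
\[\{z\in \fS:\ (a+\tau(t_j)\alpha,\,b)\in F_z\}.\]
By Lemma \ref{charts}(4), each datum therefore comes from a bounded number of pairs $p$. It remains to count the data. \\

\emph{Counting the data.} Let $N_1,\ldots,N_r$ be the matrices attached to $\fS$. By (\ref{realimag}) and Lemma \ref{charts}(2), the distance from $\alpha$ to the closed cone spanned by the vectors $N_ib$ is $O(|b|/t_j)$ for every $j$. Hence
\[\alpha=\sum_{i\in I}c_iN_ib\]
for some $I\subset \{1,\ldots,r\}$ and some real $c_i>0$. The set $I$ is non-empty because $\alpha\neq 0$. Fix $\fS$ and $I$, among the finitely many possibilities.

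Let $W\subset \Q^g\times 0$ be the sum of the images of the $N_i$ with $i\in I$, and put $k=\dim W$. Then $W$ is isotropic and contains $\gamma v$. By Lemma \ref{charts}(1), the $N_i$ with $i\in I$ define elements of $\fn(W)$. Since $v$ lies in no rich subspace, $W$ is not rich. So these $N_i$ span a space of dimension less than $k$.

After a change of basis in $GL_g(\Z)$, the subspace $W$ is spanned by the first $k$ basis vectors. The $N_i$ with $i\in I$ are then $k\times k$ matrices bordered by zeros, and the sum of these $k\times k$ matrices is positive definite. By Lemma \ref{few}, there are $O(T^{k-1/2}(\log T)^k)$ possibilities for $\alpha$ together with the first $k$ coordinates of $b$. The remaining $2g-k$ coordinates of $(a,b)$ are $O(T)$. So the number of data is $O(T^{2g-1/2}(\log T)^g)$, which proves (\ref{goal}).
\end{proof}

\subsection{Proof of the Main Theorem}

We first show that the cone $\R_{>0}\cB_1$ meets a rich isotropic subspace of dimension at least two.

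Let $P$ be the projection of $V$ onto a rational symplectic plane along its orthogonal complement. Then $\langle v,Pv\rangle=0$ for all $v$. Choose a small ball $\cB_0\subset \cB_1$ which avoids the two eigenspaces of $P$. Choose a small rational $\epsilon>0$ such that the invertible map $A=1+\epsilon P$ sends $\cB_0$ into $\cB_1$. For $v\in R\cB_0$, the vectors $v$ and $Av$ are orthogonal and linearly independent.

There are $\gg R^{2g}$ vectors $v\in R\cB_0$ for which both $v$ and $Av$ are integral. By Proposition \ref{count}, when $R$ is large we can choose such a $v$ so that each of $v$ and $Av$ lies in a rich subspace. If either of these subspaces has dimension at least two, we are done. Otherwise the lines $\Q v$ and $\Q Av$ are rich. Their span $W$ is then an isotropic plane, and $\fn(W)$ contains the independent elements $v^2$ and $(Av)^2$. So $W$ is rich. \\

Now let $W$ be a rich isotropic subspace of dimension at least two which meets $\R_{>0}\cB_1$. The rational points of $W$ in this open cone are Zariski dense in $W$. For each such point $v$, the group $\Gamma_v$ is Zariski dense in $G_v$, by Proposition \ref{stabilisers}. By Proposition \ref{induction}, $\Gamma$ is arithmetic. This proves Theorem \ref{main}. \qed

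\section{Examples of Arithmetic Monodromy}\label{examples}

\begin{example} Families of curves. \\

The Torelli map has finite fibres. Hence, by Corollary \ref{endo}, a family of smooth curves of genus $g\geq 2$ with at least $g$ moduli has monodromy of finite index in $Sp_{2g}(\Z)$, provided its geometric generic Jacobian has endomorphism ring $\Z$. This applies to every subvariety of codimension at most $2g-3$ through a very general point of the moduli space of curves.
\end{example}

\begin{example} Divisors. \\

Let $g\geq 3$, and let $S$ be a smooth connected variety which dominates an irreducible divisor in the moduli space of curves of genus $g$ with a level structure. By \cite[Theorem 1]{Ha}, the closure of $\Gamma$ in $Sp_{2g}(\widehat{\Z})$ is open, so $\Gamma$ is Zariski dense. There are $3g-4\geq g$ moduli. Theorem \ref{main} shows that $\Gamma$ itself has finite index in $Sp_{2g}(\Z)$, however singular the divisor may be.
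\end{example}

\begin{example} Hyperelliptic curves. \\

Consider a family of smooth curves $y^2=f_s(x)$, $s\in S$, where $f$ has degree $n=2g+1$ or $2g+2$ and $g\geq 2$. Suppose that the Galois group of $f$ over $\C(S)$ is the symmetric or the alternating group on $n$ letters. By a theorem of Zarhin \cite{Za}, the geometric generic Jacobian has endomorphism ring $\Z$. Hence the monodromy is arithmetic as soon as there are $g$ moduli. The full family, treated in \cite{AC}, has $2g-1$ moduli.
\end{example}

\begin{example} Lagrangian fibrations. \\

Consider a non-isotrivial Lagrangian fibration on a projective irreducible hyperk\"ahler manifold of dimension $2g$. Bakker \cite{Ba} has proved that it has maximal variation, so the Albanese varieties of the smooth fibres form a family with exactly $g$ moduli. If the geometric generic fibre has endomorphism ring $\Z$, then the monodromy group of the fibration is an arithmetic subgroup of $Sp_{2g}(\Q)$.
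\end{example}

\end{document}
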